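\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\one}{\mathbf 1}
\newcommand{\cP}{\mathcal P}\newcommand{\cE}{\mathcal E}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cK}{\mathcal K}\newcommand{\cJ}{\mathcal J}
\newcommand{\sD}{\mathsf D}\newcommand{\sH}{\mathsf H}\newcommand{\tw}{\tilde w}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\let\a=\alpha \let\b=\beta \let\g=\gamma \let\d=\delta \let\k=\kappa
\let\l=\lambda \let\L=\Lambda \let\u=\upsilon \let\vs=\varsigma

\begin{document}

\title[Incommensurate stripes and icosahedral quasicrystals]{Incommensurate stripes and icosahedral quasicrystals at positive temperature in systems with competing interactions}
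\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Gibbs states of two three dimensional systems with competing pair interactions of Kac type, at positive temperature and at fixed, finite range. The first is an Ising model. We prove that, for suitable values of a coupling parameter, it forms stripes whose wavelength is an irrational multiple of the lattice spacing. It then has a continuum of pure phases, and none of its pure phases is periodic. The second is a gas of identical particles in $\R^3$ with a smooth, translation invariant pair potential. We prove that it is an icosahedral quasicrystal at every temperature and activity for which mean field theory predicts order, once the range is large enough. In both systems the phases of the modulation are not all generated by symmetries, and dislocations are allowed. The proof is an iterated coarse graining, in which dislocations are treated as large fields and the terms that could lock the phases are eliminated by a small divisor argument.
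\end{abstract}

\maketitle

\section{Introduction and description of the models}

When attraction and repulsion compete, a system may prefer a modulated state to a uniform one. Lebowitz and Penrose \cite{LP} suggested this for Kac potentials. In the limit of infinite range the question becomes a variational problem \cite{GP,BL}. Butt\`a, Esposito, Giuliani and Marra \cite{BEGM} analyzed that problem for an Ising chain with competing Kac interactions, and showed that its low energy profiles are nearly periodic. Exactly periodic stripes have been obtained as ground states of several related models \cite{GLL,GS,DR,Re}.

These results concern minimizers. The question behind them is what the Gibbs states look like when the range is fixed and the temperature is positive. Here a new possibility appears. The wavelength selected by the interaction has no reason to fit the lattice, and Ising models with competing interactions are expected to have \emph{incommensurate} phases in three dimensions \cite{El,Bak}. Contour methods reach the commensurate phases \cite{DS}. They do not reach the incommensurate ones, which come in a continuous family and have soft fluctuations. The continuum counterpart is the quasicrystal \cite{Sh,LS}, a phase with Bragg peaks of icosahedral symmetry and no period. Such phases are seen in simulations of identical particles with oscillating pair potentials \cite{En}.

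Little is proved about non-periodic order at positive temperature; see \cite{Mi}. There are lattice examples with interactions of infinite range \cite{EMZ}. Mi\c{e}kisz and Taati \cite{MT} obtained a finite range example in four dimensions, a lattice gas built on Ammann tilings. In the continuum, positional order has been proved for models that contain a reference lattice \cite{BC,GT}, and it is excluded in two dimensions under general hypotheses \cite{FP,Ri}. The continuum transitions of \cite{LMP,OA} do not establish positional order. We know of no published proof of an incommensurate phase for Ising spins with finite range pair interactions, or of a quasicrystalline phase for particles with such interactions. This paper gives both.

Fix a smooth radial function $w\ge0$ on $\R^3$, supported in the unit ball, with $\int w=1$ and $w(0)>0$. Let $J=w*w$, and let $\g>0$ be small.

\emph{Spins.} For $\sigma\in\{\pm1\}^{\Z^3}$ and $k\in\R$, the Hamiltonian is
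\begin{equation}\label{spins}
H=-\sum_{\{x,y\}}\g^3J(\g(x-y))\cos\big(k(x_1-y_1)\big)\,\sigma_x\sigma_y .
\end{equation}
Ferromagnetic and antiferromagnetic couplings alternate along the first axis.

\emph{Particles.} Let $\mathfrak g=(1+\sqrt5)/2$. Let $k_1,\dots,k_6$ be the vectors $(\pm1,\mathfrak g,0)$, $(0,\pm1,\mathfrak g)$, $(\mathfrak g,0,\pm1)$, so that the $\pm k_j$ are the vertices of an icosahedron. Identical particles in $\R^3$ interact through
\begin{equation}\label{part}
v_\g(x)=\g^3J(\g x)\Big(a-\sum_{j=1}^6\cos(k_j\cdot x)\Big),\qquad a\ge6 .
\end{equation}
This potential is smooth, nonnegative and of finite range. Since $\mathfrak g$ is a quadratic irrational,
\begin{equation}\label{dioph}
\Big|\sum_jn_jk_j\Big|\ge c/|n|\qquad(0\ne n\in\Z^6).
\end{equation}

Gibbs states are solutions of the DLR equations at temperature $T$ and, for particles, activity $z$. Translation invariant ones exist in both models. For particles, the $n$-point correlation function of any Gibbs state is at most $z^n$.

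\section{Main results and strategy of the proof}

We denote the positions of spins or particles by $x_i$, and put $\sigma_i=1$ for particles. The Bragg amplitude at a wave vector $k$ is
\[
\mathcal A(k)=\lim_{n\to\infty}(2n)^{-3}\sum_{x_i\in[-n,n)^3}\sigma_i\,e^{-ik\cdot x_i}.
\]
In a translation invariant Gibbs state the limit exists almost surely and in $L^2$, by the ergodic theorem. It is tail measurable, and a translation by $x$ multiplies it by $e^{-ik\cdot x}$.

Let $\nu=1$ for spins and $\nu=6$ for particles. For $\psi\in\mathbb C^\nu$ set, respectively,
\[
\cP(\psi)=\int_0^{2\pi}\frac{d\tau}{2\pi}\log\cosh(|\psi|\cos\tau),\qquad
\cP(\psi)=\sum_{j=1}^6\log I_0(|\psi_j|),
\]
where $I_0$ is the modified Bessel function. For $B>2$, the function $|\psi|^2/2B-\cP(\psi)$ is minimal exactly when all $|\psi_j|$ equal a number $r=r(B)>0$. For spins we take $B=1/T$. For particles we take $B=\varrho/T$, where the mean field density $\varrho>2T$ solves
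\begin{equation}\label{mf}
z=\varrho\,e^{a\varrho/T}I_0\big(r(\varrho/T)\big)^{-6}.
\end{equation}
If $a$ is large, there is a unique solution for each $z>2Te^{2a}$; see Appendix \ref{app:A}.

\begin{theorem}[Incommensurate stripes]\label{thm1}
Let $0<T<1/2$. There are sets $\mathcal D_\g\subset(0,\pi)$ of irrational multiples of $\pi$, whose measure tends to $\pi$ as $\g\to0$, with the following property. For $\g$ small and every $k^*\in\mathcal D_\g$ there is $k$, with $|k-k^*|\le\g$, such that every translation invariant Gibbs state $\mu$ of \eqref{spins} satisfies
\begin{equation}\label{bragg}
\int\big(|\mathcal A(k_j^*)|-Tr\big)^2d\mu\le o(1),\qquad j=1,\dots,\nu,
\end{equation}
with $k_1^*=(k^*,0,0)$. Here $o(1)\to0$ as $\g\to0$, uniformly in $k^*$ and $\mu$.
\end{theorem}

\begin{theorem}[Icosahedral quasicrystal]\label{thm2}
There is an absolute constant $a_0$ such that the following holds for $a\ge a_0$, $T>0$ and $z>2Te^{2a}$. There is $\g_0>0$, locally uniform in $(T,z)$, such that for $\g<\g_0$ every translation invariant Gibbs state of \eqref{part} satisfies \eqref{bragg} with $k_j^*=s^*k_j$. The factor $s^*=1+o(\g)$ does not depend on the state or on $j$.
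\end{theorem}

\begin{corollary}\label{cor}
In the situation of either theorem, for $\g$ small:
\begin{enumerate}
\item No extremal Gibbs state is invariant under a rank three lattice of translations.
\item In any translation invariant Gibbs state, given that all $\mathcal A(k_j^*)$ are nonzero, their arguments are uniformly distributed on $(\R/2\pi\Z)^\nu$. Conditioning on the arguments gives a family of mutually singular Gibbs states, indexed by almost every point of this torus.
\end{enumerate}
\end{corollary}

The translates of one of these states fill only a null subset of the torus. The remaining degeneracy, that of the phasons, comes from no symmetry of the Hamiltonian. Note also that Theorem \ref{thm2} requires no tuning: it holds on an open set of $(T,z)$. At small $z$ the Gibbs state is unique, so there is a phase transition.

The proof introduces a field of $\nu$ angles, the local phases of the modulation. Its law resembles that of a rotator model at inverse temperature $\b\approx\g^{-3}$. Coarse graining on blocks of side $M$ multiplies $\b$ by $M$, because the dimension is three. So we can let $M$ grow as a small power of $\b$, and we can afford to lose constants at each step. The law of the angles is not invariant under a common rotation, and the terms that break this symmetry would grow like $M^3$. However, they oscillate in space, and they cancel when the wave vector is non-resonant. The wave vector is itself renormalized at each step. We keep it non-resonant by identifying it with a peak of the structure factor.

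Block spins, background fields and the separation of large fields go back to Gaw\c{e}dzki and Kupiainen \cite{GK} and Balaban \cite{Ba}. The polymer representation with extraction of a Taylor polynomial follows Brydges and Yau \cite{BY}. Rapidly growing scales and shrinking strips of analyticity are borrowed from KAM theory. We use no theorem from these works, and all the estimates are proved below.

Section \ref{sec:3} describes the coarse graining and states two propositions about it. Section \ref{sec:4} deduces the main results. The propositions are proved in Sections \ref{sec:5} and \ref{sec:6}. Section \ref{sec:7} lists open problems, and the appendices contain some technical proofs.

\section{The coarse graining procedure}\label{sec:3}

\subsection{Effective models}
Fix a small absolute constant $\k>0$. To a large number $\b$ we attach
\[
\L=\l^{-1}=\b^{\k^4},\quad R=\lceil\L^3\rceil,\quad W=\lceil\b^{\k^3}\rceil,\quad V=W^4,\quad M=\lceil\b^{\k^2}\rceil,\quad p=\b^\k .
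\]
Constants $C,c$ may depend on the model. \emph{A constant $C$ in an exponent, as in $M^C$, is absolute and independent of $\k$.} Finitely many such exponents occur. We choose $\k$ so that each of $\L^C,W^C,M^C,p^C$ is at most the $1/100$ power of $W,M,p,\b$, respectively. Distances are in the sup norm.

Let $\T=(\Z/\ell\Z)^3$ and $\theta:\T\to(\R/2\pi\Z)^\nu$. Write $[\,\cdot\,]$ for the representative in $[-\pi,\pi)^\nu$. Given a \emph{twist} $\a=(\a_1,\a_2,\a_3)$ with $\a_i\in\R^\nu$, put
\[
\eta_x=\big(\sqrt\b\,[\theta_{x+e_i}-\theta_x-\a_i]\big)_{i=1,2,3}.
\]
A site is \emph{rough} if $|\eta_x|>p$. It is \emph{calm} if no rough site lies within distance $W$. On a cube without rough sites $\eta$ has zero curl, so there is a \emph{lift}: $\theta_x=\a\cdot x+u_x/\sqrt\b$ with $u$ real and $\nabla u=\eta$.

An \emph{admissible form} is a quadratic form $h\ge0$ in $u:[-R,R]^3\cap\Z^3\to\R^\nu$ that vanishes on constants and whose translates satisfy $\sum_xh_x(u)\le\L\|\nabla u\|_2^2$ on $\Z^3$. Applying this bound to a truncation of $u-u_x$ gives $h_x(u)\le\L^C\max_{|y-x|\le R}|\nabla u_y|^2$. Define
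\[
F_x(\theta)=\l|\eta_x|^2+\one(x\text{ calm})\,h_x(u).
\]
A \emph{polymer} is a nonempty connected subset of $\T$. We write $n_{\rm r}(X)$ for the number of rough sites in $X$.

Consider probability densities $Z$ for $\theta$, given for all large multiples $\ell$ of some integer. We say that $Z\in\mathcal C(\b,\a,\rho)$ if, for some admissible $h$,
\begin{equation}\label{class}
Z(\theta)=c_\ell\,e^{-\sum_xF_x(\theta)}\sum_{\{X_i\}\text{ disjoint}}\ \prod_iK(X_i,\theta),\qquad c_\ell>0,
\end{equation}
and the following conditions hold.
\begin{enumerate}
\item $K(X,\theta)$ is real, measurable, translation covariant, and depends only on $(\theta_x,\eta_x)_{x\in X}$. Neither $\a$ nor $h$ depends on $\ell$, and for fixed $X$ neither does $K(X,\cdot)$ once $\ell$ is large.
\item The map $t\mapsto K(X,\theta+t)$, with $t$ a constant vector, is holomorphic for $\max_j|\im t_j|\le\rho$. In this strip,
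\begin{gather*}
|K(X,\theta+t)|\le a(X)\big(1+\min\{p,\max_X|\eta|\}\big)^3e^{\sqrt p\,n_{\rm r}(X)},\\
\sum_{X\ni0}a(X)e^{|X|/V}\le\b^{-1/3},
\end{gather*}
with translation invariant numbers $a(X)$.
\end{enumerate}

\begin{lemma}\label{lem:exp}
If $Z\in\mathcal C(\b,\a,\rho)$, then $c_\ell$ and $\E\exp(\frac\l2\sum_x|\eta_x|^2)$ are at most $e^{\L^C|\T|}$.
\end{lemma}

\begin{proof}
The polymer sum is at most $e^{\sqrt p\,n_{\rm r}(\T)+|\T|}$, so $Z\le c_\ell\exp(|\T|-\frac\l2\sum|\eta_x|^2)$. It remains to bound $c_\ell$. Take $\theta$ within $\b^{-1/2}$ of a linear map on $\T$ whose slope is $\a+O(1/\ell)$. Then $|\eta|\le C$ and $\sum_{X\ni x}|K(X,\theta)|e^{|X|/V}\le1/V$. By the Koteck\'y--Preiss criterion \cite{KP}, this inequality implies that the polymer sum is at least $e^{-|\T|/V}$. Integrate over these $\theta$, and use $Z\ge0$ and $\int Z=1$.
\end{proof}

\subsection{From the microscopic system to the angles}
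From now on we multiply all positions by $\g$. For spins put $N=\g^{-3}$, $A=0$ and $q_1=ke_1/\g$. For particles put $N=\varrho\g^{-3}$, $A=aB$ and $q_j=k_j/\g$. Here we define $\varrho$ by \eqref{mf} with $ze^{v_\g(0)/2T}$ in place of $z$, which changes it by $o(1)$. In both cases the Boltzmann factor, diagonal terms included, is
\begin{equation}\label{boltz}
\exp\Big\{-\frac1{2N}\sum_{i,i'}\sigma_i\sigma_{i'}J(x_i-x_{i'})\Big(A-B\sum_j\cos\big(q_j\cdot(x_i-x_{i'})\big)\Big)\Big\}.
\end{equation}
The activity of the particles becomes $Ne^{A-\cP_*}$, where $\cP_*=\cP(r,\dots,r)$. Let $f(\psi)=|\psi|^2/2B-\cP(\psi)$ minus its minimum.

Put $\d=N^{-\k^5}$. Choose a grid $\bar\d\Z^3$ with $\d/2\le\bar\d\le2\d$; for spins, $\bar\d/\g$ must be an integer. Let
\[
\u=\bar\d^{\,3},\qquad \tw(x)=\frac{w(x)}{\u\sum_{y\in\bar\d\Z^3}w(x-y)}.
\]
Then $\u\sum_y\tw(x-y)=1$ and $\int\tw=1$. By Poisson summation, $\tw-w$ and all its derivatives are $O(N^{-\infty})$, that is, smaller than any power of $1/N$. The local order parameters are
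\[
m_j(y)=N^{-1}\sum_i\sigma_i\,w(x_i-y)\,e^{-iq_j\cdot(x_i-y)}.
\]
Let $\tilde m_j$ be defined in the same way with $\tw$. At each grid site put $\psi_{y,j}=B\tilde m_j(y)+\text{noise}$. The noises are independent complex Gaussians with density proportional to $e^{-N\u|\cdot|^2/2B}$. Finally, let $\theta^{(0)}_{y,j}=\arg\psi_{y,j}$. We identify the grid with $\Z^3$, or with $\T$ under periodic boundary conditions.

\begin{proposition}\label{prop1}
Let $\g$ be small. For particles assume $a\ge a_0$. For spins assume
\begin{equation}\label{D0}
|e^{ink}-1|\ge\g^{1/2}\qquad(0<|n|\le\g^{-1/10}).
\end{equation}
Under the periodic Gibbs measure, the law of $\theta^{(0)}$ is in $\mathcal C(N,\a^{(0)},\d^6)$, where $\a^{(0)}_{i,j}=\bar\d\,q_j\cdot e_i$. Moreover, $\E\exp(\frac18N\u\sum_yf(\psi_y))\le e^{\L^C|\T|}$.
\end{proposition}

\subsection{Block spins}
Fix a smooth $g\ge0$, supported in $(-1,1)^3$ and positive on $[-\frac12,\frac12]^3$, with $\sum_{b\in\Z^3}g(x-b)=1$. Let $B_b$ be the block of sites $x$ with $x/M-b\in[-\frac12,\frac12)^3$, and let
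\[
(Gu)_b=M^{-3}\sum_xg(x/M-b)\,u_x .
\]
Note that $G$ preserves constants. Put $\b'=M\b$; primes will denote the parameters attached to $\b'$. Given $\theta$, draw the block spins $\Theta_b$ independently, with density proportional to $e^{-|v_b|^2}$, where componentwise
\[
v_b=\sqrt{\b'}\,\Big[\Theta_b-\arg\Big(\sum_xg(x/M-b)\,e^{i(\theta_x-\a\cdot(x-Mb))}\Big)\Big].
\]
The normalization does not depend on $\theta$. On the null set where the sum vanishes, we set the bracket equal to $-\pi$. Define
\[
\hat\eta_b=\big(\sqrt{\b'}\,[\Theta_{b+e_i}-\Theta_b-M\a_i]\big)_i,\qquad \cE_b=|v_b|^2+\sum_{x\in B_b}|\eta_x|^2 .
\]
A bar, as in $\bar\cE_b$, denotes the average over $|b'-b|\le3$. For all configurations,
\begin{equation}\label{poin}
|\hat\eta_b|^2\le C\bar\cE_b,\qquad \b\,\big|[\theta_x-\Theta_b-\a\cdot(x-Mb)]\big|^2\le M^C\bar\cE_b\quad(x\in B_b).
\end{equation}
Indeed, let $o_x=e^{i(\theta_x-\a\cdot x)}$. By the Poincar\'e inequality, its variance over the blocks near $b$ is at most $C\bar\cE_b/\b'$. This bounds both $|(Go)_b-(Go)_{b+e_i}|^2$ and $(1-|(Go)_b|)^2$, which gives the first inequality. For the second, use also $|o_x-(Go)_b|\le CM\max|\eta|/\sqrt\b$.

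\begin{proposition}\label{prop2}
Let $\b$ be large and $2\L^{-1/2}\le\rho\le1$. Suppose that the law of $\theta$ is in $\mathcal C(\b,\a,\rho)$, and that
\begin{equation}\label{NR}
\max_i|e^{in\cdot\a_i}-1|\ge M^{-1/2}\qquad(n\in\Z^\nu,\ 0<|n|\le\L).
\end{equation}
Then the law of $\Theta$ is in $\mathcal C(\b',\a',\rho-\L^{-1/2})$ for some $\a'$ with $|\a'-M\a|\le\b'^{-1/2}$.
\end{proposition}

\section{Proof of the main results}\label{sec:4}

Put $\b_0=N$, $\b_{l+1}=M_l\b_l$ and $L_l=M_0\cdots M_{l-1}$. These numbers do not depend on the grid. We have $\sum_l\L_l^{-1/2}\ll\d^6$. So we may iterate Proposition \ref{prop2}, starting from Proposition \ref{prop1}, for as long as \eqref{NR} holds. If it can be applied $l$ times, we say that \emph{level $l$ is reached}. We then have a field $\theta^{(l)}$ on $L_l\bar\d\Z^3$ and a twist $\a^{(l)}$. Define wave vectors by $\a^{(l)}_{i,j}=L_l\bar\d\,q_j^{(l)}\cdot e_i$. Then $q_j^{(0)}=q_j$ and
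\begin{equation}\label{dq}
|q_j^{(l+1)}-q_j^{(l)}|\le C\b_{l+1}^{-1/2}/(\d L_{l+1}).
\end{equation}

Let $\mu$ be a translation invariant Gibbs state. Let $\Sigma_j$ be the spectral measure of the stationary field $m_j$, which does not depend on the grid. Put $\epsilon_l=1/(\d L_lM_l^2)$, and note that $\epsilon_0=o(1)$.

\begin{lemma}\label{lem:peak}
We have $\||m_j(0)|-r/B\|_{L^2(\mu)}=o(1)$. If level $l$ is reached, the $\Sigma_j$-mass outside the ball of radius $\epsilon_l$ around $q^{(l)}_j$ is $o(1)$. These bounds are uniform in $l$, $\mu$, $k$ and the grid.
\end{lemma}

\begin{proof}
Adjoin $\psi,\theta^{(0)},\dots,\theta^{(l)}$ to $\mu$ by the local rules above. Take a cube of side proportional to $\ell$, and remove a boundary layer of fixed width. In what remains, $\mu$ is bounded by $e^{O(\ell^2)}$ times the periodic Gibbs measure. For spins this holds because the interaction is bounded. For particles it holds because $v_\g\ge0$, so that deleting the particles of a layer changes partition functions by a factor $e^{O(\ell^2)}$. Apply Jensen's inequality to the exponential bounds of Lemma \ref{lem:exp} and Proposition \ref{prop1}, use stationarity, and let $\ell\to\infty$. We obtain
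\[
\E|\eta^{(l')}_x|^2\le\L_{l'}^C\quad(l'\le l),\qquad \E f(\psi_y)\le\L_0^C/N.
\]
Since $f\ge c\sum_j(|\psi_j|-r)^2$ and the noise in $\psi$ is small, $\|m_j(y)-(r/B)e^{i\theta^{(0)}_{y,j}}\|_2=o(1)$ on the grid. This proves the first claim.

For a site at position $y$, put $\vartheta^{(l')}_y=\theta^{(l')}_{y,j}-q_j^{(l)}\cdot y$. By \eqref{poin}, \eqref{dq} and $\E|v_b|^2\le C$, the $L^2$ distance on the circle between $\vartheta^{(l')}$ at a site and $\vartheta^{(l'+1)}$ at its block is at most $\b_{l'}^{-1/3}$. At level $l$, the values at two sites $CM_l^3$ steps apart differ by at most $CM_l^3\L_l^C\b_l^{-1/2}$ in $L^2$. Summing these bounds gives
\[
\big\|e^{-iq_j^{(l)}\cdot y}m_j(y)-m_j(0)\big\|_2=o(1)\qquad(|y|\le\d L_lM_l^3)
\]
for grid points $y$. The estimate extends to the other $y$, because $e^{-iq_j\cdot y}m_j(y)$ has bounded gradient in $L^2$. Its square is $\int|e^{i(q-q_j^{(l)})\cdot y}-1|^2\,\Sigma_j(dq)$. Averaging over $y$ proves the second claim.
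\end{proof}

Suppose that every level can be reached, possibly with different grids, and that $q_j^{(l)}\to q_j^*$. Then $\Sigma_j$ has all but $o(1)$ of its mass at $q_j^*$. By the mean ergodic theorem, $m_j(0)$ is within $o(1)$ in $L^2$ of the spatial average of $e^{-iq_j^*\cdot y}m_j(y)$. Since $q_j^*-q_j=o(1)$, this average is $(1+o(1))\mathcal A(\g q_j^*)/(N\g^3)$. As $N\g^3/B=T$, we get \eqref{bragg}. It remains to secure \eqref{NR} at all levels.

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix the grid. Let $\mathcal D_\g$ consist of the $k^*\in(0,\pi)$ that satisfy \eqref{D0} with $2\g^{1/2}$ in place of $\g^{1/2}$, and
\[
|e^{inL_l\bar\d k^*/\g}-1|\ge2M_l^{-1/2}\qquad(l\ge0,\ 0<|n|\le\L_l).
\]
These conditions force $k^*/\pi$ to be irrational. They exclude a measure of at most $C\g^{2/5}+C\sum_l\L_lM_l^{-1/2}=o(1)$.

Fix $k^*\in\mathcal D_\g$ and $I=[k^*-\g,k^*+\g]$. Condition \eqref{D0} holds on $I$. Let $I_\pm$ be the set of $k\in I$ such that, in every translation invariant Gibbs state, more than half of the mass of $\Sigma_1$ lies in $\{0<\pm(\g q\cdot e_1-k^*)<\pi\}$. The sets $I_\pm$ are disjoint. They are open in $I$, because invariant Gibbs states for parameters $k_n\to k$ have subsequences converging to one for $k$, and the spectral measures converge weakly along them. By Lemma \ref{lem:peak} with $l=0$, we have $k^*\pm\g\in I_\pm$. Since $I$ is connected, some $k\in I$ lies in neither set.

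For this $k$, Lemma \ref{lem:peak} forces $|q_1^{(l)}\cdot e_1-k^*/\g|\le\epsilon_l$ whenever level $l$ is reached. Hence $\a_1^{(l)}=L_l\bar\d k^*/\g+O(M_l^{-2})$, and \eqref{NR} holds. So all levels are reached, and the limit $\g q_1^*$ has first component $k^*$. Its other components vanish, because reflections of the second and third coordinates permute the invariant Gibbs states.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Here we tune the grid, which is not part of the model. Choose $x^*\in[\d/\g,\d/\g+1]$ such that
\[
\max_i\Big|\exp\Big(iL_lx^*\sum_jn_jk_j\cdot e_i\Big)-1\Big|\ge2M_l^{-1/2}\qquad(l\ge0,\ 0<|n|\le\L_l).
\]
By \eqref{dioph}, the excluded set has measure at most $C\sum_l\L_l^7M_l^{-1/2}<1$. Fix a Gibbs state invariant under translations and under the icosahedral group.

Suppose that some grid reaches level $l$. The measure $\Sigma_j$ is invariant under the fivefold rotation about $k_j$. So the ball of Lemma \ref{lem:peak} meets its rotated image, and $q_j^{(l)}$ is within $C\epsilon_l$ of the axis. The group is transitive on the vectors $\pm k_j$. Hence there is a single number $s_l=1+o(\g)$ with $|q_j^{(l)}-s_lq_j|\le C\epsilon_l$ for all $j$.

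Now take the grid $\bar\d=\g x^*/s_l$, and suppose that it reaches a level $l'\le l$. The two balls that carry most of $\Sigma_j$ must intersect. So the wave vectors of the new grid satisfy $|q_j^{(l')}-s_lq_j|\le C\epsilon_{l'}$. Therefore $\a^{(l')}_{i,j}=L_{l'}x^*k_j\cdot e_i+O(M_{l'}^{-2})$, and \eqref{NR} holds at level $l'$. It follows that the new grid reaches level $l+1$.

Every grid reaches level $0$, so by induction every level is reached by some grid. The intersection argument also gives $|s_{l+1}-s_l|\le C\g\epsilon_l$, so $s_l\to s^*$. The vectors $q_j^{(l)}$ do not depend on the Gibbs state, and so \eqref{bragg} holds for every invariant $\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that an extremal state is periodic, and average it over translations. In the averaged state the tail variables $|\mathcal A(k_j^*)|$ are constant, and by \eqref{bragg} they are nonzero. So each $\mathcal A(k_j^*)$ is a nonzero constant in the extremal state, and $k_j^*\cdot x\in2\pi\Z$ for all periods $x$. This contradicts the irrationality of $k^*/\pi$, respectively of $\mathfrak g$.

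For (2), the law of the arguments is invariant under the subgroup $\{(k_j^*\cdot x)_j\}$, which is dense by Kronecker's theorem. Conditioning on a tail variable preserves the DLR equations.
\end{proof}

\section{Proof of Proposition \ref{prop1}}\label{sec:5}

\subsection{An integration lemma}
Both propositions rest on the following lemma, proved in Appendix \ref{app:B}. Fix $\b$, $\a$, $\rho$ and an admissible $h$. Besides $\theta_x$, each site carries a variable $\xi_x\in\R^n$, with $n\le M^4$, and an independent copy $\omega_x$ of some random element. The latter has a size $\vs_x=\vs(\omega_x)\ge0$ with $\E e^{\vs^2}\le2$.

A site is \emph{bad} if it is rough, or if $|\xi_x|>p^{3/4}$, or if $\vs_x>p^{3/4}$. It is \emph{regular} if no bad site lies within distance $2W$. The \emph{clusters} are the connected components of the $8W$-neighborhood of the bad set. We write $n_{\rm b}(Y)$ for the number of bad sites in $Y$.

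Let $s_x(\theta,\xi,\omega)$ be complex, possibly $+\infty$, and depend only on the variables within distance $2W$ of $x$. Below, $e^{-s_x}$ and $f_i$ are holomorphic under $\theta\to\theta+t$ in the strip of width $\rho$, and all bounds are required throughout the strip.

\begin{itemize}
\item[(H1)] At regular sites, $|s_x-F_x-Q_x|\le\b^{-2/5}$. Here $Q_x$ is a polynomial in $(\eta,\xi)$ of range $2W$ that vanishes at $\xi=0$. It satisfies $\sum_x\partial Q_x/\partial\xi_y=\xi_y$ if no rough site lies within $4W$ of $y$.
\item[(H2)] If $\xi$ vanishes outside the $4W$-neighborhood of the bad set, then for every cluster $Y$,
\[
\re\sum_{x\in Y}\big(s_x-F_x+\vs_x^2-\b^{-1}|\xi_x|^2\big)\ge p\,n_{\rm b}(Y).
\]
\item[(H3)] $\mathcal G=\sum_I\prod_{i\in I}f_i$ is a sum over sets $I$ of pairwise compatible objects. Object $i$ has a connected support $X_i$, and $f_i$ depends only on $(\theta,\eta,\xi,\omega)$ in $X_i$. Objects with disjoint supports are compatible. Each object is either small or rare. The \emph{small} ones satisfy $|f_i|\le a_i$, with $\sum_{i:X_i\ni x}a_ie^{3|X_i|/V}\le\b^{-1/4}$ for all $x$. The \emph{rare} ones satisfy $|X_i|\le V$ and $|f_i|\le\one(n_{\rm b}(X_i)>0)$, and at most $M^4$ of them contain any given site.
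\end{itemize}

\begin{lemma}\label{lem:int}
Under (H1)--(H3), $\int d\xi\,\E_\omega\,e^{-\sum_xs_x}\mathcal G$ has the form \eqref{class} with $c_\ell=(2\pi)^{n|\T|/2}$. The activities are local and holomorphic, and
\begin{gather*}
\Big|K(X)-\sum_{i\text{ small},\,X_i=X}\E f_i\Big|\le a'(X)e^{\sqrt p\,n_{\rm r}(X)},\\
\sup_x\sum_{X\ni x}a'(X)e^{|X|/V}\le\b^{-3/8}.
\end{gather*}
Here $\xi$ is standard Gaussian under $\E$.
\end{lemma}

The construction of $K$ is explicit and local. It therefore inherits translation covariance, and independence of $\ell$, from the data.

\subsection{The action}
In the rest of this section $\b=N$, $\rho=\d^6$, and distances are measured in $\R^3$. Note that $\d^{-C}\ll\L$. For a grid function put $\tw*\varphi(x)=\u\sum_y\tw(x-y)\varphi_y$. Let $\Psi_j=\tw*(\psi_{y,j}e^{-iq_j\cdot y})$.

In \eqref{boltz}, replace $J(x-x')$ by $\u\sum_y\tw(x-y)\tw(x'-y)$. The error in the pair potential is symmetric, smooth, grid periodic and of range $2$. It is $O(N^{-\infty})$ with all its derivatives. Localize it with the partition of unity $\u\tw(\frac{x+x'}2-y)$, expand in a Fourier series, and polarize. This writes minus the error as
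\[
\sum_y\sum_m\pm e_m(x-y)\,e_m(x'-y),\qquad \sum_m\|e_m\|_\infty\le N^{-20},
\]
with real functions $e_m$ supported within distance $3$ of the origin. For independent standard Gaussians $\omega_{y,m}$, put
\[
\mathcal N(x)=\sum_{y,m}\sqrt{\pm1}\,\omega_{y,m}e_m(x-y),\qquad \vs_y=\tfrac12N^{20}\sum_m\|e_m\|_\infty|\omega_{y,m}|.
\]
The error then contributes the factor $\E_\omega\exp\sum_i\sigma_i\mathcal N(x_i)$ to \eqref{boltz}. By Jensen's inequality, $\E e^{\vs^2}\le2$.

Multiplying by the conditional density of $\psi$ cancels the $B$ term of \eqref{boltz}. It leaves the factor $\exp\{-N\u\sum_y|\psi_y|^2/2B+\sum_i\sigma_i\mathfrak h(x_i)\}$, where
\[
\mathfrak h(x)=\sum_j\re\big(\Psi_j(x)e^{iq_j\cdot x}\big)+\mathcal N(x).
\]
Each real part is a cosine of the angles, which gives its continuation in $t$. Let $\mathrm{Jac}_y=\sum_j\log(|\psi_{y,j}|/r)$, the contribution of polar coordinates.

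\emph{Spins.} Summing over $\sigma$ gives $\prod_x2\cosh\mathfrak h(x)$. Call $x$ tame if $|\psi_y|\le\d^{-5}$ and $\vs_y\le N^3$ for all $y$ within distance $5$. Then $|\im\mathfrak h(x)|\le1/2$ throughout the strip, so $\log\cosh\mathfrak h(x)$ is holomorphic. For tame $x$ put $\pi(x,y)=\u\tw(x-y)$. For other $x$, let $\pi(x,\cdot)$ be the indicator of the nearest grid site, with a fixed rule for ties. Up to a constant, the weight is $e^{-\sum s_y}$, with
\[
s_y=N\u\Big\{f(\psi_y)+\int\tw(x-y)\,\tw*\cP(\psi)\,dx\Big\}-\sum_x\pi(x,y)\log\cosh\mathfrak h(x)-\mathrm{Jac}_y .
\]

\emph{Particles.} The $A$ term of \eqref{boltz} equals $\E\exp(i\sum_{i}\Phi(x_i))$. Here $\Phi=\tw*\varphi$, and the $\varphi_y$ are independent real Gaussians with variance $A/N\u$. The $A$ term is superstable, which justifies exchanging $\E_\omega$ with the sum over particles. At fixed $\psi,\omega,\varphi$, this sum is $\exp\{Ne^{A-\cP_*}\int e^{i\Phi+\mathfrak h}dx\}$. It is entire in $\varphi$ and bounded on horizontal strips. So we may shift the contour,
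\[
\varphi_y\to\varphi_y+i(A+P_y+d_y),\qquad P_y=\cP(\psi_y)-\cP_*,\qquad d=d^1+d^2+d^3,
\]
where
\[
d^1=-\mathsf T\big(P\,\one(|P|\le N^{-1/4})\big),\quad d^2_y=5|\psi_y|\one(|\psi_y|>r_1),\quad d^3_y=2N^{-20}\!\!\sum_{|y'-y|\le4}\!\!\vs_{y'} .
\]
Here $r_1$ is a large constant. To define $\mathsf T$, let $\mathsf J$ be the operator on the grid with $\u\sum\varphi\,\mathsf J\varphi=\int(\tw*\varphi)^2$, so that $0\le\mathsf J\le1$. Then $\mathsf T$ is a polynomial in $\mathsf J$, of degree at most $\log^2N$, equal to $(1+A\mathsf J)^{-1}+O(N^{-\infty})$. In particular $|d^1|\le N^{-1/5}$.

Put $D=\tw*d$. Using $\u\sum(i\varphi-d)=\int(i\Phi-D)$, we find that the weight is a constant times $e^{-\sum s_y}$, with
\begin{align*}
s_y=N\u\Big\{&f(\psi_y)+\frac{(\varphi_y+i(P_y+d_y))^2}{2A}\\
&+\int\tw(x-y)\big[1+i\Phi-D-e^{i\Phi-D-\tw*\cP(\psi)+\mathfrak h}\big]dx\Big\}-\mathrm{Jac}_y .
\end{align*}
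The shifts $d^2$ and $d^3$ make the exponential bounded by a constant, for all fields and all $t$ in the strip.

\subsection{Averaging the fast phases}
By convexity, $\Gamma=\tw*\cP(\psi)-\cP(\Psi)\ge0$. For spins, let
\[
s_y^0=N\u\Big\{f(\psi_y)+\int\tw(x-y)\Gamma\,dx\Big\}-\mathrm{Jac}_y .
\]
For particles, obtain $s_y^0$ from $s_y$ by dropping $d^3$ and replacing the exponential with $e^{i\Phi-D-\Gamma}$. In both cases $s^0_y$ does not depend on $t$. Let $\mathfrak m_y$ and $\mathfrak s_y$ be the maxima of $|\psi|+|\varphi|$ and of $\vs$ within distance $10$ of $y$, with $\varphi=0$ for spins. We claim that
\begin{align}
|s_y-s_y^0|&\le N^{-2}\qquad\text{if }\mathfrak m_y\le\d^{-5},\ \mathfrak s_y\le N^3,\label{av1}\\
\re s_y&\ge\re s^0_y-N^{-2}(1+\mathfrak m_y^2+\mathfrak s_y^2)-CN\u\,\mathfrak m_y\one(\mathfrak m_y>\d^{-5})\quad\text{always}.\label{av2}
\end{align}

In the situation of \eqref{av1}, dropping $\mathcal N$ and $d^3$ costs at most $N^{-10}$. What remains is a sum or integral over $x$ of a function $\mathcal F(x,\tau)$, evaluated at $\tau_j=q_j\cdot x$. This function is periodic in $\tau$ and compactly supported in $x$. Its derivatives of order $s$ are at most $C_s\d^{-5s-5}$. Expand it in a Fourier series in $\tau$. The modes $|n|>\g^{-1/10}$ contribute $O(N^{-\infty})$, by smoothness in $\tau$. The other nonzero modes oscillate in $x$ with frequency at least $\g^{-1/2}$. This follows from \eqref{dioph} for particles, and from \eqref{D0} and Poisson summation for spins. So they also contribute $O(N^{-\infty})$. The zero mode gives $s_y^0$, by the definition of $\cP$.

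For \eqref{av2} in the remaining cases, use $\re\log\cosh\mathfrak h\le|\mathfrak h|$ for spins. For particles, dropping $\mathcal N$ and $d^3$ costs at most $N^{-10}(1+\mathfrak m_y^2+\mathfrak s_y^2)$, and both exponentials are bounded.

\subsection{Small fields}
For particles, Appendix \ref{app:A} gives $f\ge c_0P^2/B$ with $c_0$ absolute. Also, $f\ge|\psi|^2/4B$ for $|\psi|>r_1$. The definition of $\mathsf T$ gives $\sum(d^1)^2\le4\sum P^2$ and $\int(\tw*d^1)^2\le\u\sum P^2/A$. So if $a=A/B$ exceeds an absolute constant and $r_1$ is large,
\begin{equation}\label{dom}
\u\sum_y\Big\{\frac{(P_y+d^1_y+d^2_y)^2}{2A}+d_y^2\Big\}+\int(\tw*d^1)^2\le\frac\u2\sum_yf(\psi_y).
\end{equation}

Write $|\psi_{y,j}|=r+\zeta^{\rm r}_{y,j}/\sqrt N$ and $\varphi_y=\zeta^\varphi_y/\sqrt N$. We set $s_y=+\infty$ if one of these radii is not positive. Where $\zeta$ and $\eta$ are at most $p^C$, Taylor's formula gives
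\[
s_y^0=h^\flat_y(u)+\tilde Q_y(\zeta)+O(N^{-1/2}p^C).
\]
Here $\tilde Q_y$ is a quadratic form. The form $h_y^\flat$ is a positive constant times $\u\int\tw(x-y)\mathrm{Var}_x(u)\,dx$, where $\mathrm{Var}_x$ is the variance for the weights $\u\tw(x-\cdot)$. There is no term mixing $u$ and $\zeta$, because the Hessian of $\cP$ is diagonal in polar coordinates. We have $h_y^\flat\ge\d^C|\nabla u_y|^2$ and $\sum_yh^\flat_y\le\d^{-C}\|\nabla u\|_2^2$. So $h_y=h_y^\flat-\l|\nabla u_y|^2$ is admissible.

The imaginary part of $\sum_y\tilde Q_y$ is $N\u\sum\varphi\,(A^{-1}(P+d^1)+\mathsf Jd^1)$, with $P$ linearized. By the choice of $\mathsf T$, this form is $O(N^{-\infty})$. The real part does not couple $\zeta^{\rm r}$ and $\zeta^\varphi$. Its spectrum lies in $[c\u,C\u]$, by \eqref{dom} applied to small fields. Approximating the inverse square root by a polynomial, we obtain a real block diagonal operator $S$, of range at most $\log^5N$, with
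\[
\sum_y\tilde Q_y(S\xi)=\tfrac12\langle\xi,(1+\mathsf E)\xi\rangle,\qquad\|\mathsf E\|=O(N^{-\infty}).
\]
Change variables to $\zeta=S\xi$. By \eqref{av1}, (H1) holds with $Q_y=\tilde Q_y(S\xi)-\frac12\xi_y\cdot(\mathsf E\xi)_y$. All ranges are smaller than $R$ in grid units.

\subsection{Large fields}
Put $D_1=\tw*d^1$. Let $\cJ_y\ge0$ be $N\u\int\tw(x-y)\Gamma\,dx$ for spins, and $N\u\int\tw(x-y)e^{-D_1}(1-e^{-\Gamma})\,dx$ for particles. For particles, the real part of the square bracket in $s^0_y$ is at least
\[
e^{-D_1}(1-e^{-\Gamma})-D_1^2-\tw*d^2 .
\]
Let $Y$ be a cluster as in (H2), so that $\zeta$ vanishes near its boundary. We sum \eqref{av2} over $Y$ and use \eqref{dom}. A site where $|\psi|+|\varphi|=\mathfrak m>\d^{-5}$ contributes at most $CN\mathfrak m\le C\d^2N\u\mathfrak m^2$ to the sum of the last terms of \eqref{av2}. This, and $\mathrm{Jac}_y$, are absorbed by $f$ and $\varphi^2$. Hence
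\begin{equation}\label{stab0}
\re\sum_Ys_y\ge\sum_Y\Big\{\frac{N\u}4\Big(f(\psi_y)+\frac{\varphi_y^2}A\Big)+\cJ_y-\frac{\vs_y^2}2-C\Big\},
\end{equation}
where the $\varphi$ term is absent for spins. The same bound holds for $Y=\T$ and arbitrary $\xi$.

Next,
\begin{equation}\label{coer0}
|\eta_y|^2\le\d^{-C}\Big(\cJ_y+N\u\sum_{|y'-y|\le3}f(\psi_{y'})\Big).
\end{equation}
This is trivial if one of the radii involved is outside $[r/2,2r]$. Otherwise, it follows from the uniform convexity of $\cP$ on bounded sets and from $w(0)>0$.

We now compare with $F_y$, in three cases.
\begin{itemize}
\item If $y$ is not calm, $F_y=\l|\eta_y|^2$. Since $\l\d^{-C}$ is a negative power of $N$, \eqref{coer0} pays for $2F_y$.
\item If $y$ is calm and $|\zeta^{\rm r}|\le p^3$ within distance $3$, then $\cJ_y\ge F_y-1$ by Taylor's formula.
\item If $y$ is calm and $|\zeta^{\rm r}_{y'}|>p^3$ for such a $y'$, then $F_y\le\L^Cp^2\le p^{-1}N\u f(\psi_{y'})$.
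\end{itemize}
Also, $\sum_Y|\xi_y|^2\le CN\u\sum_Y(f+\varphi^2)$. Therefore
\[
\re\sum_Y(s_y-F_y+\vs_y^2)\ge\l p^2n_{\rm r}(Y)+\sum_Y\big(c|\xi_y|^2+\tfrac12\vs_y^2\big)-C|Y| .
\]
Since $|Y|\le W^Cn_{\rm b}(Y)$, this implies (H2).

Lemma \ref{lem:int} with $\mathcal G=1$ now gives \eqref{class} with the required bounds. The activities are real. Indeed, complex conjugation is undone by changing the signs of $\varphi$ and of the $\omega_{y,m}$ with imaginary coefficient.

Finally, multiply the weight by $\exp(\frac18N\u\sum f)$ and integrate, using \eqref{stab0} with $Y=\T$. The result is at most $c_\ell e^{\L|\T|}$. Lemma \ref{lem:exp} completes the proof. \qed

\section{Proof of Proposition \ref{prop2}}\label{sec:6}

Put $\tilde K(X)=K(X)e^{-\sqrt p\,n_{\rm r}(X)}$. Up to a constant, the joint density of $(\theta,\Theta)$ is
\begin{equation}\label{joint}
e^{-\sum_b\bar\cS_b}\sum_{\{X_i\}\text{ disjoint}}\ \prod_i\tilde K(X_i)\prod_{x\notin\cup X_i}(1+f_x),
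\end{equation}
where $f_x=e^{-\sqrt p\,\one(x\text{ rough})}-1$ and
\[
\cS_b=|v_b|^2+\sum_{x\in B_b}\big(F_x-\sqrt p\,\one(x\text{ rough})\big)\ge\frac\l2\cE_b .
\]
We shall integrate over $\theta$ by applying Lemma \ref{lem:int} on the block lattice, with parameter $\b'$ and $\vs=0$.

\subsection{The linear problem}
For real fields $u$ on the sites and $U$ on the blocks, define
\begin{align*}
e_b(u,U)&=M|U_b-(Gu)_b|^2+\sum_{x\in B_b}|\nabla u_x|^2,\\
E_b(u,U)&=M|U_b-(Gu)_b|^2+\sum_{x\in B_b}\big(\l|\nabla u_x|^2+h_x(u)\big).
\end{align*}
They arise from lifts $\theta_x=\a\cdot x+u_x/\sqrt\b$ and $\Theta_b=M\a\cdot b+U_b/\sqrt\b$, for which $\hat\eta=\sqrt M\nabla U$. Let $\sD$ be the operator of the form $\sum_bE_b(u,0)$. By the Poincar\'e inequality,
\begin{equation}\label{Dbd}
c\l(-\Delta+M^{-2})\le\sD\le C\L(-\Delta+M^{-2}).
\end{equation}
The next lemma is proved in Appendix \ref{app:C}.

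\begin{lemma}\label{lem:lin}
There are real operators $S$, from sites to sites, and $\sH$, from blocks to sites, with the following properties. They have range at most $MR/4$ and commute with block translations.
\begin{enumerate}
\item $2S^*\sD S=1+O(\b^{-100})$ and $\sD\sH-MG^*=O(\b^{-50})$ in operator norm.
\item $\sH$ preserves constants, and $\sum_bE_b(\sH U,U)\le C\L M\|\nabla U\|_2^2$.
\item Up to errors $O(\b^{-50})$, the kernels $\sH(x,b)$ and $SS^*(x+y,x+y')$ are restrictions of smooth functions of $x\in\R^3$. The derivatives of these functions of order $j\le11$ are at most $\L^CM^{-j}$. The extension of $SS^*$ is a matrix in $(y,y')$ that is bounded below by $c\l$.
\end{enumerate}
\end{lemma}

Subtracting a constant from $U$, we get for $x\in B_b$
\begin{equation}\label{bg}
|\nabla\sH U(x)|\le\L^CM^{-3/2}\max|\hat\eta|,\qquad E_b(\sH U,U)\le\L^C\max|\hat\eta|^2,
\end{equation}
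where the maxima are over the blocks within distance $R$ of $b$. Put $h_b^\flat=\bar E_b(\sH U,U)$, regarded as a form in $\sqrt MU$. The Poincar\'e inequality and Lemma \ref{lem:lin} give
\begin{equation}\label{flat}
h^\flat_b\ge c\l|\hat\eta_b|^2,\qquad\sum_bh_b^\flat\le C\L\|\hat\eta\|_2^2 .
\end{equation}

\subsection{The first order term}
Call $X$ \emph{short} if $|X|\le W^5$, and let $x_X$ be its first site in lexicographic order. With $\xi$ standard Gaussian, define
\[
K^1_b(U)=\sum_{X\text{ short}}g(x_X/M-b)\,\E\,\tilde K\big(X,\a\cdot x+(\sH U+S\xi)/\sqrt\b\big).
\]
The next lemma is the only place where \eqref{NR} is used.

\begin{lemma}\label{lem:first}
There is a real polynomial $\cT_b$ of degree two in the variables $\hat\eta_{b'}$, $|b'-b|<R$, with the following properties. It is translation covariant, its coefficients are at most $\b^{-1/3}M^C$, and in the strip of width $\rho-\L^{-1/2}$,
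\[
|K_b^1-\cT_b|\le\b^{-1/3}M^{-1}\big(1+\max_{|b'-b|\le R}|\hat\eta_{b'}|\big)^3 .
\]
\end{lemma}

\begin{proof}
Expand $\tilde K(X,\theta+t)=\sum_{n\in\Z^\nu}e^{in\cdot t}K_n(X,\theta)$. Then
\[
|K_n|\le e^{-\rho|n|}a(X)(1+\max_X|\eta|)^3,
\]
where $|n|$ is the $\ell^1$ norm. In the narrower strip, the $n$th term thus keeps a factor $e^{-|n|/\sqrt\L}$. These factors sum to at most $\L^C$, and those with $|n|>\L$ sum to $O(\b^{-\infty})$.

Fix a short $X$ with $x_X=0$. The expectation of $K_n(X+x,\cdot)$ equals
\[
e^{in\cdot\a\cdot x}\;e^{in\cdot\sH U(x)/\sqrt\b}\;\Upsilon_n(\mathsf m_x,\mathsf C_x).
\]
Here $\Upsilon_n(\mathsf m,\mathsf C)$ is the integral of $K_n(X,\a\cdot y+u_y/\sqrt\b)$ against the Gaussian with mean $\mathsf m$ and covariance $\mathsf C$, on $X$ and its neighbors. Its arguments are $\mathsf m_x(y)=\sH U(x+y)-\sH U(x)$ and $\mathsf C_x(y,y')=SS^*(x+y,x+y')$. The dimension, $\|\mathsf C_x\|$ and $\|\mathsf C_x^{-1}\|$ are at most $W^C$. Differentiating the Gaussian density shows that $\Upsilon_n$ and its derivatives up to order $10$ are at most $W^Ce^{-\rho|n|}a(X)(1+|\mathsf m|)^3$. No smoothness of $K$ is needed for this.

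Define $\cT_b$ by keeping only $n=0$, and replacing $\Upsilon_0$ with its Taylor polynomial of degree two at $\mathsf m=0$. Put $\mathfrak n=M^{-3/2}\max|\hat\eta|$, so that $|\mathsf m_x|\le W^C\mathfrak n$ by \eqref{bg}. There are $CM^3$ values of $x$. If $\mathfrak n\ge1$, both $K^1_b$ and $\cT_b$ are at most $\b^{-1/3}W^CM^3\mathfrak n^3$, which suffices. If $\mathfrak n\le1$, the Taylor remainders obey the same bound.

It remains to treat $0<|n|\le\L$ when $\mathfrak n\le1$. Replace the kernels by their smooth extensions in $\mathsf C_x$ and in $\sH U(x)=U_b+\sum_{|b'-b|\le R}\sH(x,b')(U_{b'}-U_b)$. The error is negligible. The function that multiplies $e^{in\cdot\a\cdot x}$, including the factor $g(x/M-b)$, then has compact support. Its tenth derivatives are at most $W^Ce^{-\rho|n|}a(X)M^{-10}$. Sum by parts ten times in the direction given by \eqref{NR}. The sum over $x$ is at most $W^Ce^{-\rho|n|}a(X)M^{3+5-10}$, as required.
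\end{proof}

\subsection{The new twist and the new action}
On constant gradients $\hat\eta\equiv d$, the polynomial $h^\flat_b-\cT_b$ is strictly convex, by \eqref{flat}. Its minimizer satisfies $|d|\le\b^{-1/3}M^C$. Put $\a'=M\a+d/\sqrt{\b'}$. From now on, rough and calm \emph{blocks} are defined through $\a'$, $p'$ and $W'$. At blocks that are not rough, $\hat\eta=\eta'+d$. In general, $|\hat\eta|$ and $|\eta'|$ differ by at most $1$.

Let $\cT^{(2)}$ be the quadratic part of $\cT$. In terms of $\eta'$,
\[
h_b^\flat-\cT_b=\mathrm{const}+\sum_{|y|<R}c_y\cdot\eta'_{b+y}+h^\flat_b(\eta')-\cT_b^{(2)}(\eta').
\]
By the choice of $d$, we have $\sum_yc_y=0$. The constant and the $c_y$ are at most $\b^{-1/3}M^C$. Choose $\varepsilon=\b^{-1/3}M^C$ with $|\cT_b^{(2)}|\le\varepsilon\sum_{|y|<R}|\eta'_{b+y}|^2$, and set
\[
h'_b=h_b^\flat(\eta')-\cT_b^{(2)}(\eta')+\varepsilon\sum_{|y|<R}\big(|\eta'_{b+y}|^2-|\eta'_b|^2\big)-\l'|\eta'_b|^2 .
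\]
Since $\L'/\L\to\infty$, \eqref{flat} shows that $h'$ is admissible for $\b'$. This defines $F'_b$. Let $j_y(\eta)=(c_y\cdot\eta-\varepsilon|\eta|^2)\one(|\eta|\le p')$, and put
\[
s_b=\bar\cS_b-\cT_b\one(b\text{ calm})-\mathrm{const}-\sum_{|y|<R}\big(j_y(\eta'_{b+y})-j_y(\eta'_b)\big).
\]
The $j$ terms sum to zero over $b$. Moreover, $|s_b-\bar\cS_b|\le1$ always. At calm blocks,
\begin{equation}\label{calm}
s_b-F_b'=\bar\cS_b-h_b^\flat,\qquad |F_b'-h_b^\flat|\le1 .
\end{equation}

Next we define the background $\theta^0(\Theta)$. Let $x\in B_b$. If no rough block lies within distance $R$ of $b$, put $\theta^0_x=\a\cdot x+\sH U(x)/\sqrt\b$, using a lift $U$. Otherwise put $\theta^0_x=\Theta_b+\a\cdot(x-Mb)$. In both cases $\theta^0(\Theta+t)=\theta^0(\Theta)+t$. Change variables by
\[
\theta=\theta^0+\zeta/\sqrt\b,\qquad\zeta=S\xi .
\]
We set $s_b=+\infty$ unless $\zeta_x/\sqrt\b\in[-\pi,\pi)^\nu$ on $B_b$. The Jacobian is constant, and $\xi_b$ denotes the collection of the $\xi_x$, $x\in B_b$. When $s_b<\infty$, \eqref{poin} gives
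\begin{equation}\label{zeta}
\sum_{x\in B_b}|\zeta_x|^2\le M^C\sum_{|b'-b|\le R}\bar\cE_{b'} .
\end{equation}

\emph{Hypothesis (H1).} Near a regular block we have $|\zeta|\le M^Cp'^{3/4}\ll p$. By \eqref{bg}, also $|\nabla\sH U|\le p/M$. So all nearby sites are calm. Expanding the argument in $v_b$ gives $\cS_b=E_b(\sH U+\zeta,U)+O(\b^{-1/2}p^C)$. By \eqref{calm}, (H1) holds with
\[
Q_b=\bar E_b(\sH U+S\xi,U)-h^\flat_b-2\xi_b\cdot\big(S^*(\sD\sH-MG^*)U\big)_b-\xi_b\cdot\big((S^*\sD S-\tfrac12)\xi\big)_b .
\]
The last two terms are negligible, since $\sD\sH-MG^*$ annihilates constants.

\emph{Hypothesis (H3).} Let $\square_b$ be the cube of radius $2W'$ around $b$. The density \eqref{joint} is a constant times $e^{-\sum s_b}\mathcal G$, with the following objects.
\begin{enumerate}
\item For short $X$ and each $b$, the object $g(x_X/M-b)\tilde K(X)$, with support $\square_b$.
\item For the other $X$, the object $\tilde K(X)$. Its support $X'$ is the $2R$-neighborhood of the blocks that meet $X$.
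\item For $x\in B_b$, the object $f_x$, with support $\square_b$.
\item For each $b$, the object $e^{-\cT_b\one(b\text{ calm})}-1$, with support $\square_b$.
\end{enumerate}
Objects of types (1)--(3) are compatible when their sets of sites are disjoint. Those of type (4) are compatible with all others. Type (3) is rare, because a rough site forces a bad block nearby.

For type (2), $|X'|\le CR^3(1+|X|/M)$, so $3|X'|/V'\le1+|X|/2V$. As $|X|>WV$, their total weight is $O(\b^{-\infty})$. Types (1) and (4) have total weight at most $\b^{-1/3}p^C\le\b'^{-1/4}$. So types (1), (2) and (4) are small.

If $\square_b$ contains no rough block, the first order term of Lemma \ref{lem:int} on $\square_b$ is $K_b^1-\cT_b+O(\b^{-2/3}p^C)$. If it contains one, the factor $e^{\sqrt{p'}}$ allowed in the definition of $\mathcal C$ makes this term negligible. By Lemma \ref{lem:first}, the new activities then satisfy the required bound, with
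\[
\sum_{X\ni0}a(X)e^{|X|/V'}\le CV'\b^{-1/3}M^{-1}+2\b'^{-3/8}\le\b'^{-1/3}.
\]
So the proposition follows once (H2) is verified.

\subsection{Large fields}
Let $Y$ be a cluster as in (H2), and assume that all $s_b$, $b\in Y$, are finite. Call a block \emph{huge} if $\cE_b>p^3$. Huge blocks occur only within distance $2R$ of bad ones. Let the \emph{core} $\cK$ consist of the rough blocks and the huge blocks of $Y$. Put
\[
\chi_b=\exp\big\{-(\mathrm{dist}(b,\cK)-3R)_+/\sqrt{W'}\big\},\qquad\mathcal L=\{b\in Y:\mathrm{dist}(b,\cK)>2R\},
\]
with $\chi=0$ if $\cK$ is empty. The weight $\chi$ changes by a factor at most $2$ over distances of order $R$. Near the boundary of $Y$, we have $\zeta=0$, the fields are at most $p^C$, and $\chi=O(\b^{-\infty})$. So boundary terms below are $O(|Y|)$. We shall use coercivity on the part $\chi$ of the action, and the Gaussian structure on the part $1-\chi$.

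\emph{Step 1: away from the core.} Let $b$ be at distance more than $R+10$ from $\cK$. By \eqref{zeta}, $|\zeta|\le p^2$ near $B_b$. So $u=\sH U+\zeta$ is a lift of $\theta$ there, although $u$ may have rough sites. Put $z_b=e_b(\zeta,0)$. Let $\mathcal X_b$ be the bilinear form of $E_b$, evaluated at $(\sH U,U)$ and $(\zeta,0)$.

Suppose that $x\in B_b$ is not calm. Since $|\nabla\sH U|\le p/M$, we have $\max_{|y-x|\le W}|\nabla\zeta_y|\ge p/2$. Therefore
\[
h_x(u)-h_x(\zeta)+\sqrt p\le\L^CM^{-1}\max_{|y-x|\le W}|\nabla\zeta_y|^2 .
\]
Up to $O(\b^{-1/2}p^C)$, $\cS_b$ is $E_b(u,U)$ minus the terms $h_x(u)$ at non-calm sites and $\sqrt p$ at rough sites. Since $h\ge0$, we obtain
\begin{equation}\label{tan}
\cS_b\ge E_b(\sH U,U)+2\mathcal X_b+\l z_b-M^{-1/2}\bar z_b-1 .
\end{equation}
Also, $z_b\le2e_b(u,U)+2e_b(\sH U,U)$. With \eqref{poin} and \eqref{bg}, this gives
\begin{equation}\label{spare}
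\sum_{\mathcal L}\chi_b\big(\bar z_b+|\hat\eta_b|^2\big)\le\L^C\sum_Y\chi_b\bar\cE_b+C|Y| .
\end{equation}

\emph{Step 2: the cross term.} Split $\zeta=\sum_{b'}g(\cdot/M-b')\zeta$, and correspondingly $\bar{\mathcal X}_b=\sum_{|b'-b|\le6}\mathcal X_{b,b'}$. For $b'\in\mathcal L$, Lemma \ref{lem:lin}(1) gives $\sum_b\mathcal X_{b,b'}=O(\b^{-1})$. By the Cauchy--Schwarz and Poincar\'e inequalities and \eqref{bg},
\[
|\mathcal X_{b,b'}|\le\L^C\Big(\bar z_{b'}+\max_{|b''-b'|\le R}|\hat\eta_{b''}|^2\Big).
\]
So we may replace the weight $1-\chi_b$ by $\chi_{b'}-\chi_b$, which is $O(\chi_{b'}/\sqrt{W'})$. By \eqref{spare},
\begin{equation}\label{cross}
\Big|\sum_Y(1-\chi_b)\bar{\mathcal X}_b\Big|\le\frac{\L^C}{\sqrt{W'}}\sum_Y\chi_b\bar\cE_b+C|Y| .
\end{equation}
Now use $\chi_b\bar\cS_b\ge\frac\l2\chi_b\bar\cE_b$, and use \eqref{tan} for $(1-\chi_b)\bar\cS_b$. With \eqref{spare} and \eqref{cross}, this yields
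\begin{equation}\label{low}
\sum_Ys_b\ge\sum_Y(1-\chi_b)h_b^\flat+\frac\l4\sum_Y\chi_b\bar\cE_b+\L^{-C}\sum_{\mathcal L}\bar z_b-C|Y| .
\end{equation}

\emph{Step 3: comparison with $F'$.} If $b$ is not calm, then $F_b'\le2\l'|\hat\eta_b|^2+1$. By \eqref{poin}, \eqref{flat} and $\l'\ll\l$, this is at most $(1-\chi_b)h^\flat_b+\frac\l{16}\chi_b\bar\cE_b+1$.

If $b$ is calm, then $F'_b\le h_b^\flat+1\le\L^Cp'^2$. The part $\chi_bh_b^\flat$ is at most $1$, unless $b$ is within $W'$ of the core. In that case the nearest core block is huge, since $b$ is calm. Each huge block is charged at most $W^Cp'^2\ll\l p^3$ in this way. So these terms sum to at most $\frac\l{16}\sum\chi_b\bar\cE_b$. Hence
\[
\sum_Y(s_b-F'_b)\ge\frac\l8\sum_Y\chi_b\bar\cE_b+\L^{-C}\sum_{\mathcal L}\bar z_b-C|Y| .
\]

By \eqref{poin}, the first sum is at least $cp'^2n_{\rm r}(Y)$. By \eqref{zeta}, it controls $\zeta$ on $Y\setminus\mathcal L$. By the Poincar\'e inequality, the second sum controls $\zeta$ on $\mathcal L$. Both controls lose only a factor $M^C$. Finally, $\sum_Y|\xi_b|^2\le C\L\sum|\zeta_x|^2$, with $x$ running over the blocks of $Y$, by Lemma \ref{lem:lin}(1). Therefore
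\[
\sum_Y(s_b-F_b')\ge M^{-C}\Big(p'^2n_{\rm r}(Y)+\sum_Y|\xi_b|^2\Big)-C|Y| .
\]
Since $M^{-C}p'^{3/2}\gg p'$ and $|Y|\le W^Cn_{\rm b}(Y)$, (H2) follows. \qed

\section{Conclusions}\label{sec:7}

In three dimensions, the modulated order predicted by mean field theory for \eqref{spins} and \eqref{part} survives at finite range and positive temperature, with a slightly shifted wave vector. It does so even though it is incommensurate, and neither reflection positivity nor correlation inequalities are needed. Three questions remain open.

(1) For spins, the wave numbers $k^*$ that we obtain fill most of $(0,\pi)$, so uncountably many values of $k$ give incommensurate phases. We have not shown that these values of $k$ have positive measure. Nor have we treated the locked phases expected at resonant values.

(2) Our interactions oscillate many times within their range, which makes the mean field problem explicit. The three dimensional analogue of the Hamiltonian of \cite{BEGM}, or the model of \cite{El}, would require a replacement for Proposition \ref{prop1}.

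(3) The potential \eqref{part} has icosahedral symmetry but is not radial. For a radial potential, rotating the pattern costs no energy, and the coercive term $\l|\eta|^2$ is lost.

\appendix

\section{The mean field functions}\label{app:A}

Both functions $\cP$ are smooth, have positive definite Hessian, and grow at most linearly. Let $y(s)$ be the contribution of one component, as a function of $s=|\psi_j|^2$. The product formulas for $\cosh$ and $I_0$ show that $y''<0$, $y'(0)=1/4$ and $y'(\infty)=0$. So for $B>2$, the function $s/2B-y(s)$ has a unique minimum, which is nondegenerate and lies at some $s=r^2>0$. Hence $f\ge c\sum_j(|\psi_j|-r)^2$.

For particles, $y=\sum_n\log(1+s/\jmath_n^2)$, where the zeros $\jmath_n$ of the Bessel function are comparable to $n$. The inverse function satisfies
\[
s''(y)=\sum_n(s+\jmath_n^2)^{-2}\Big/\Big(\sum_n(s+\jmath_n^2)^{-1}\Big)^3 .
\]
Numerator and denominator are both comparable to $(1+s)^{-3/2}$. So $s''$ is bounded below by an absolute constant, and $f\ge c_0(\cP-\cP_*)^2/B$.

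The minimizer solves $s'(y)=2B$, so $dy/dB=2/s''$ is bounded by an absolute constant. For $a$ large, the right side of \eqref{mf} therefore increases from $2Te^{2a}$ to $\infty$ as $\varrho$ increases from $2T$.

\section{Proof of Lemma \ref{lem:int}}\label{app:B}

At regular sites put $\mathsf r_x=s_x-F_x-Q_x$, and elsewhere put $\mathsf r_x=0$. Replace $s_x$ by $s_x-\mathsf r_x$. To compensate, add objects $e^{-\mathsf r_x}-1$, supported on cubes of radius $2W$, with $a_i=2\b^{-2/5}$. All objects added in this proof are compatible with all others.

Let $\xi^\circ$ equal $\xi$ on the $4W$-neighborhood of the bad set, and zero elsewhere. Moving from $\xi$ to $\xi^\circ$ does not change the bad set, and it affects $s_x$ only at regular sites. So (H1) gives the exact identity
\[
e^{-\sum s_x}=e^{-\sum F_x-\frac12\sum|\xi_x|^2}\prod_{Y\text{ cluster}}g_Y,\qquad
g_Y=\exp\sum_{x\in Y}\Big(F_x-s_x(\theta,\xi^\circ,\omega)+\tfrac12|\xi^\circ_x|^2\Big).
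\]
For each connected set $Y$, add the object $(g_Y-1)\one(Y\text{ is a cluster})$. Its support is the $9W$-neighborhood of $Y$. The integral is now $(2\pi)^{n|\T|/2}e^{-\sum F_x}$ times the expectation of a gas of objects under a product measure.

Call a family of objects connected if the overlap graph of their supports is connected. Families with disjoint supports are independent and compatible. This gives \eqref{class}, with $K(X)$ the sum of $\E\prod_{i\in I}f_i$ over the connected compatible families $I$ whose supports have union $X$.

Assign $a_i=\b^{-1}$ to rare objects and $a_Y=\b^{-|Y|}$ to cluster objects. At most $C^m$ connected sets of size $m$ contain a given site. So for these two kinds, $\sum_{X_i\ni x}a_ie^{3|X_i|/V}\le M^C/\b$. We claim that, for every family $I$ with union $X$,
\begin{equation}\label{fam}
\E\prod_{i\in I}|f_i|\le e^{\sqrt p\,n_{\rm r}(X)+|X|/V}\prod_{i\in I}2a_i .
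\end{equation}

Suppose that the product is nonzero. Then each rare object contains a bad site, and the clusters in $I$ are disjoint, with $|Y|\le W^Cn_{\rm b}(Y)$. Therefore
\[
\prod_{i\in I}|f_i|\le e^{\sqrt p\,n_{\rm b}(X)}\prod_{i\in I}a_i\prod_{Y\in I}(1+|g_Y|).
\]
Put $\mathsf u_x=\exp((\frac12-\b^{-1})|\xi_x|^2+\vs_x^2)$. Then $\E\mathsf u_x\le2\b^{n/2}\le e^{M^C}$. By (H2),
\[
e^{\sqrt p\,n_{\rm b}(Y)}|g_Y|\le\prod_{x\in Y}\frac{\mathsf u_x}{\E\mathsf u_x}.
\]
A site that is not rough is bad with probability at most $e^{-p}$. So $\E e^{\sqrt p\,\one(x\text{ bad})}\le(1+\b^{-1})e^{\sqrt p\,\one(x\text{ rough})}$. Independence over sites now gives \eqref{fam}.

It remains to sum \eqref{fam}. Put $\tilde a_i=2a_ie^{2|X_i|/V}$ and
\[
\mathfrak t=\sup_x\sum_{X_i\ni x}\tilde a_ie^{|X_i|/V}\le C\b^{-1/4}.
\]
A connected family that covers $x$ has a spanning tree rooted at an object containing $x$. Since $\mathfrak t\le1/V$, induction on the depth shows that these trees have total $\tilde a$-weight at most $\mathfrak t$. Those with at least two objects have weight at most
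\[
\sum_{X_i\ni x}\tilde a_i\big(e^{\mathfrak t|X_i|}-1\big)\le V\mathfrak t^2 .
\]
Single objects other than the small ones of (H3) contribute at most $CV\b^{-2/5}$. The total is less than $\b^{-3/8}$. All bounds are uniform in the strip, so $K$ is holomorphic. \qed

\section{Proof of Lemma \ref{lem:lin}}\label{app:C}

We work on $\Z^3$. Operators of finite range then descend to large tori with the same bounds.

The kernel of $(-\Delta+M^{-2})^{-1/2}$ decays exponentially at rate $c/M$, by analyticity of its symbol. Let $S_0$ be its truncation at distance $M\log^2\b$. By \eqref{Dbd}, the operator $\mathsf Y=2S_0\sD S_0$ has spectrum in $[c/\L,C\L]$. The binomial series gives a polynomial $\Pi$, of degree at most $\L^2\log^2\b$, with $\mathsf Y\,\Pi(\mathsf Y)^2=1+O(\b^{-\infty})$. Put $S=S_0\Pi(\mathsf Y)$. Its range is at most $MR/20$. Moreover, $2S^*\sD S=1+O(\b^{-\infty})$ and $2SS^*=\sD^{-1}+O(\b^{-\infty})$.

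Let $\mathsf PU(x)=\sum_bg(x/M-b)U_b$, and define
\[
\sH=\mathsf P-2SS^*(\sD\mathsf P-MG^*).
\]
The bracket annihilates constants, so $\sH$ preserves them. Also, $\sH=M\sD^{-1}G^*+O(\b^{-\infty})$, which completes (1). The correction to $\mathsf P$ is a Newton step for the energy, and it lowers the energy because $2S^*\sD S\le2$. Since $\sum_bE_b(\mathsf PU,U)\le C\L M\|\nabla U\|_2^2$, we get (2).

For (3), write $\sD=\mathsf Q+MG^*G$, where $\mathsf Q\ge-\l\Delta$ is translation invariant. For $x\in\R^3$, define $G_x$ using $g((\cdot+x)/M-b)$, and let $\sD_x=\mathsf Q+MG_x^*G_x$. This operator also satisfies \eqref{Dbd}. The required extensions are $M(\sD_x^{-1}G_x^*)(0,b)$ and $\frac12\sD_x^{-1}(y,y')$. We have
\[
\|\partial_x^jG_x\|\le CM^{-3/2-j},\qquad\|\sD_x^{-1}\|\le C\L M^2,\qquad\|\sD_x^{-1}\d_y\|_2\le\L^CM^{1/2},
\]
where $\d_y$ is a unit vector at $y$. The last bound holds for $(\mathsf Q+M^{-2})^{-1}$ by Fourier transform. It passes to $\sD_x^{-1}$ by the resolvent identity, since $\|\sD_x^{-1}(M^{-2}-MG_x^*G_x)\|\le C\L$.

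These estimates bound the first extension by $\L^C$. The second is at most $C\L$, by \eqref{Dbd} and the finiteness of the Green function of $\Z^3$. Since $\|\partial_x^j\sD_x\|\le CM^{-2-j}$ for $j\ge1$, each derivative gains a factor $\L^C/M$. Finally, $\sD_x\le C\L$ gives the lower bound on the covariance. \qed

\begin{thebibliography}{99}
\bibitem{Bak} P. Bak, Commensurate phases, incommensurate phases and the devil's staircase, Rep. Prog. Phys. 45 (1982).
\bibitem{Ba} T. Balaban, A low temperature expansion for classical $N$-vector models. I, Comm. Math. Phys. 167 (1995).
\bibitem{BC} R. Bauerschmidt, D. Conache, M. Heydenreich, F. Merkl, S. Rolles, Dislocation lines in three-dimensional solids at low temperature, arXiv:1811.12812.
\bibitem{BY} D. Brydges, H.-T. Yau, Grad $\phi$ perturbations of massless Gaussian fields, Comm. Math. Phys. 129 (1990).
\bibitem{BEGM} P. Butt\`a, R. Esposito, A. Giuliani, R. Marra, Froth-like minimizers of a non local free energy functional with competing interactions, arXiv:1206.3846.
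\bibitem{BL} P. Butt\`a, J. L. Lebowitz, Local mean field models of uniform to nonuniform density fluid-crystal transitions, J. Phys. Chem. B 109 (2005).
\bibitem{DR} S. Daneri, E. Runa, A rigorous approach to pattern formation for isotropic isoperimetric problems with competing nonlocal interactions, arXiv:2406.13773.
\bibitem{DS} E. I. Dinaburg, Ya. G. Sinai, An analysis of ANNNI model by Peierls' contour method, Comm. Math. Phys. 98 (1985).
\bibitem{El} R. J. Elliott, Phenomenological discussion of magnetic ordering in the heavy rare-earth metals, Phys. Rev. 124 (1961).
\bibitem{En} M. Engel, P. F. Damasceno, C. L. Phillips, S. C. Glotzer, Computational self-assembly of a one-component icosahedral quasicrystal, Nature Materials 14 (2015).
\bibitem{EMZ} A. C. D. van Enter, J. Mi\c{e}kisz, M. Zahradn\'ik, Nonperiodic long-range order for fast-decaying interactions at positive temperatures, J. Stat. Phys. 90 (1998).
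\bibitem{FP} J. Fr\"ohlich, C.-E. Pfister, On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems, Comm. Math. Phys. 81 (1981).
\bibitem{GP} D. J. Gates, O. Penrose, The van der Waals limit for classical systems. I, Comm. Math. Phys. 15 (1969).
\bibitem{GK} K. Gaw\c{e}dzki, A. Kupiainen, Block spin renormalization group for dipole gas and $(\nabla\phi)^4$, Ann. Phys. 147 (1983).
\bibitem{GLL} A. Giuliani, J. L. Lebowitz, E. H. Lieb, Periodic minimizers in 1D local mean field theory, arXiv:0712.2330.
\bibitem{GS} A. Giuliani, R. Seiringer, Periodic striped ground states in Ising models with competing interactions, arXiv:1509.00057.
\bibitem{GT} A. Giuliani, F. Theil, Long range order in atomistic models for solids, arXiv:1907.07923.
\bibitem{KP} R. Koteck\'y, D. Preiss, Cluster expansion for abstract polymer models, Comm. Math. Phys. 103 (1986).
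\bibitem{LMP} J. L. Lebowitz, A. Mazel, E. Presutti, Liquid-vapor phase transitions for systems with finite-range interactions, J. Stat. Phys. 94 (1999).
\bibitem{LP} J. L. Lebowitz, O. Penrose, Rigorous treatment of the van der Waals--Maxwell theory of the liquid-vapor transition, J. Math. Phys. 7 (1966).
\bibitem{LS} D. Levine, P. J. Steinhardt, Quasicrystals: a new class of ordered structures, Phys. Rev. Lett. 53 (1984).
\bibitem{Mi} J. Mi\c{e}kisz, Fluctuations of local patterns in non-periodic uniquely ergodic systems, arXiv:2611.16685.
\bibitem{MT} J. Mi\c{e}kisz, S. Taati, Quasicrystalline Gibbs states in 4-dimensional lattice-gas models with finite-range interactions, arXiv:2512.24436.
\bibitem{OA} OpenAI, A radial continuum phase transition with algebraic decay, preprint (2026), github.com/openai/math.
\bibitem{Re} D. Reggiani, Global minimality of lamellae for isotropic Ohta--Kawasaki and Yukawa energies, arXiv:2610.08485.
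\bibitem{Ri} T. Richthammer, Translation-invariance of two-dimensional Gibbsian point processes, arXiv:0706.3637.
\bibitem{Sh} D. Shechtman, I. Blech, D. Gratias, J. W. Cahn, Metallic phase with long-range orientational order and no translational symmetry, Phys. Rev. Lett. 53 (1984).
\end{thebibliography}

\end{document}
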